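# Beurling's theorem for polynomially generated invariant subspaces on the polydisk

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Beurling's theorem, the shift-invariant subspace of $H^2$ generated by a family of polynomials is determined by their common zeros in the open disk. We prove the analogous theorem on the polydisk, in every dimension and every finite multiplicity. A function in $H^2(\mathbb D^d)\otimes\mathbb C^r$ lies in the invariant subspace generated by a family of polynomials if and only if, near each point of $\mathbb D^d$, it is a holomorphic combination of them. In particular, the Douglas–Paulsen conjecture on closed polynomial ideals is true for all $d$. The theorem also holds in $H^p(\mathbb D^d)$ for $1<p<\infty$, and for the kernels $\prod_k(1-z_k\overline{w_k})^{-t}$ with $t>1-1/d$. It fails for $0<t<1-1/d$.

## 1. Introduction

### 1.1. Beurling-type theorems and the main result

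Beurling's theorem [5] answers two questions about the shift on $H^2$. It gives the form of a nonzero invariant subspace, namely $\theta H^2$ with $\theta$ inner. It also identifies the subspace generated by given functions: $\theta$ is the greatest common divisor of their inner factors. For polynomial generators, $\theta$ is the finite Blaschke product formed from their common zeros in $\mathbb D$. Zeros on the circle have no effect.

The first question has been studied for general reproducing kernels. Building on work of Clouâtre, Hartz and Schillo [8], Luo, McCullough and Tsikalas [19] characterize, under regularity assumptions, the *Beurling–Lax–Halmos pairs*. These are the pairs of kernels $(k,\ell)$ for which every invariant subspace $\mathcal M$ of $\mathcal H_\ell\otimes\mathcal E$ is the range of a partially isometric multiplier from some $\mathcal H_k\otimes\mathcal F$. The Hardy space of the polydisk is one of their main examples. The multiplier is obtained by factoring $\ell_{\mathcal M}/k$, where $\ell_{\mathcal M}$ is the kernel of $\mathcal M$, so one must already know which functions belong to $\mathcal M$.

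On the polydisk, the second question is difficult even for polynomial generators. Their common zero set can be singular, can be tangent to the faces of the polydisk, and can meet the torus in sets of positive dimension. Our main result, Theorem 1.1, shows that the answer is nevertheless the classical one: only the zeros in the open polydisk matter, counted with their full multiplicity structure.

### 1.2. Definitions and the main theorem

Let $\mathcal R=\mathbb C[z_1,\dots,z_d]$. A *module* is an $\mathcal R$-submodule of $\mathcal R^r$, or of $E[z]=E\otimes\mathcal R$ for a finite-dimensional space $E$. Let $\mathcal O_a$ be the ring of holomorphic germs at $a$. A holomorphic function $f$ on an open set $\Omega$ *belongs locally* to a module $M$ if its germ at each $a\in\Omega$ lies in $\mathcal O_aM$. A *jet functional* on $\mathbb D^d$ is a finite linear combination of derivatives of the components of $f$ at one point of $\mathbb D^d$.

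For $t>0$, let $\mathcal H_t$ be the Hilbert function space on $\mathbb D^d$ with kernel
$$\ell_t(z,w)=\prod_{k=1}^d(1-z_k\overline{w_k})^{-t}.$$
Thus $\mathcal H_1$ is the Hardy space and $\mathcal H_2$ is the Bergman space. The spaces with $t<1$ are of Dirichlet type. We call $X$ *admissible* if
$$X=H^p(\mathbb D^d)\ \text{ with }1<p<\infty,\qquad\text{or}\qquad X=\mathcal H_t\ \text{ with }t>1-\tfrac1d .$$
For a module $M\subseteq\mathcal R^r$, we write $[M]$ for its closure in $X^r$. It is the shift-invariant subspace generated by any generating set of $M$.

**Theorem 1.1.** *Let $X$ be admissible, let $M\subseteq\mathcal R^r$ be a module and let $f\in X^r$. The following are equivalent.*

*(i) $f\in[M]$;*

*(ii) $f$ belongs locally to $M$ on $\mathbb D^d$;*

*(iii) every jet functional on $\mathbb D^d$ that annihilates $M$ annihilates $f$.*

*Moreover, $[M]$ is the range of a bounded projection on $X^r$.*

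The substance of the theorem is that (ii) implies (i). The bound $1-1/d$ cannot be lowered (Example 7.4).

### 1.3. The Douglas–Paulsen conjecture

An ideal $I\subseteq\mathcal R$ is *contracted* if $[I]\cap\mathcal R=I$. Its *algebraic components* are the zero sets of its associated primes, embedded primes included. In $H^2(\mathbb D^d)$, an ideal is contracted if each of its algebraic components meets $\mathbb D^d$ [10, 11]. Douglas and Paulsen [10] conjectured the converse; see also [7]. Gelca [16] proved it for $d=2$. To our knowledge it has remained open for $d\ge3$. It follows from the case of Theorem 1.1 in which $f$ is a polynomial.

**Corollary 1.2.** *Let $X$ be admissible, or let $X=H^p(\mathbb D^d)$ with $0<p\le1$. Let $M=\bigcap_jM_j$ be an irredundant primary decomposition in $\mathcal R^r$, and let $V_j$ be the zero set of the prime associated with $M_j$. Then*
$$[M]\cap\mathcal R^r=\bigcap\{M_j:\ V_j\cap\mathbb D^d\ne\emptyset\}.$$
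*In particular, an ideal is contracted if and only if each of its algebraic components meets $\mathbb D^d$. A family of polynomials generates $X$ if and only if it has no common zero in $\mathbb D^d$.*

For a single polynomial in $H^2(\mathbb D^d)$, the last assertion is due to Neuwirth, Ginsberg and Newman [20]. Ahern and Clark [1] described the invariant subspaces of finite codimension. For the spaces $\mathcal H_t$ on the bidisk, the cyclic polynomials are determined in [4]. Density and closure theorems for ideals under strict convexity or pseudoconvexity hypotheses are due to Putinar and Salinas [21, 22]. The polydisk does not satisfy such hypotheses.

### 1.4. The method

We pass to a product of half-planes and construct a projection onto the functions that belong locally to $M$. The projection is an integral of rational functions whose numerators lie in $M$. Its construction rests on a division theorem that is uniform over all affine images of $M$.

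Boundedness on Bergman spaces follows from size estimates alone. On the Hardy space, size estimates lose powers of a logarithm, because there are $d$ independent scales. We recover this loss by making the projection depend smoothly on the rescaled module. Its commutators with translations are then controlled by logarithmic derivatives of the Plücker coordinates of $M$, and these satisfy a multiparameter Carleson estimate.

Several of the tools come from earlier work. Division by a Neumann series in weighted $\ell^1$ norms goes back to Grauert, Hironaka and Galligo; see [15]. Lifting successively through modules of relations follows Hörmander [17, §7.6]. The calculus of weights is Andersson's [2, 3], and the organization of the final estimate is modeled on the product $T(1)$ theorem [18]. On the ball, the Arveson–Douglas conjecture was recently proved by Bruce and Dor-On [6] and by Ding, Fang and Tang. The paper [9] of the latter authors also uses limits of rescaled ideals and division estimates. We do not use the results of [6] or [9].

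### 1.5. Organization

Section 2 collects background. Section 3 proves the uniform division theorem, and Section 4 derives a reproducing formula from it. Section 5 contains the Carleson estimate. Theorem 1.1 and Corollary 1.2 are proved in Section 6. Section 7 gives consequences and examples, and Section 8 lists open questions.

## 2. Preliminaries

This section records the algebraic facts we need, transfers the problem to half-planes and fixes the square function used later. Constants $C$ may depend on $M$, $X$ and the auxiliary choices, but not on $f$ or $w$.

### 2.1. Local membership

We write $N_{\le k}$ for the elements of a module $N$ of degree at most $k$. We use three standard facts [12, 17, 23].

**(L1)** The ring $\mathcal O_a$ is faithfully flat over the localization $\mathcal R_a$. In particular, a holomorphic solution of a homogeneous linear system with polynomial coefficients belongs locally to the module of polynomial solutions.

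**(L2)** (Cartan's Theorem B.) If $f$ belongs locally to $N$ on a polydisk, then $f$ is a combination of generators of $N$ with coefficients holomorphic on that polydisk.

**(L3)** (Krull's theorem.) If $\mathfrak m_a$ is the maximal ideal of $\mathcal O_a$, then $\mathcal O_aM=\bigcap_n(\mathcal O_aM+\mathfrak m_a^n\mathcal O_a^r)$.

Elements of $M$ and of $\mathcal O_aM$ have the same finite jets at $a$. Hence (L3) shows that items (ii) and (iii) of Theorem 1.1 are equivalent. It also shows that local membership is preserved by locally uniform limits, so (i) implies (ii).

### 2.2. Half-planes

Let $\mathbb H$ be the upper half-plane, and write $w=x+\mathrm iy\in\mathbb H^d$. Products and quotients of vectors are taken coordinatewise. For $A\subseteq\{1,\dots,d\}$, let $A'$ be its complement, and put
$$y_A=\prod_{k\in A}y_k,\qquad \partial_A=\prod_{k\in A}\frac{\partial}{\partial z_k},\qquad \mathbf y=y_1\cdots y_d .$$
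We attach parameters to an admissible space as follows:
$$(p,\alpha,\tau)=(p,0,2/p)\ \text{ for }H^p,\qquad (p,\alpha,\tau)=(2,1-t,t)\ \text{ for }\mathcal H_t .$$
Thus $\alpha<1/d$ and $\tau>0$.

Let $\lambda_k(z)=(z_k-\mathrm i)/(z_k+\mathrm i)$. The map
$$Uf(z)=\prod_k(z_k+\mathrm i)^{-\tau}\,f(\lambda(z))$$
is a multiple of an isometry from $X$ onto a space $Y$ of functions on $\mathbb H^d$. For $X=H^p$ we have $Y=H^p(\mathbb H^d)$. For $X=\mathcal H_t$, a comparison of kernels shows that $Y$ consists of the functions
$$f(z)=\int_{(0,\infty)^d}e^{\mathrm iz\cdot\xi}\hat f(\xi)\,d\xi,\qquad \|f\|^2=\int|\hat f(\xi)|^2\prod_k\xi_k^{\alpha}\,d\xi<\infty .$$
The space $Y$ is reflexive, so bounded pointwise convergence in $Y$ implies weak convergence. The maps $f\mapsto\mathbf y^{\tau/2}f(x+y\,\cdot)$ are isometries of $Y$. Therefore
$$|f(w)|\le C\|f\|\,\mathbf y^{-\tau/2}.\tag{2.1}$$

Put $\varphi_\epsilon(z)=\prod_k(1-\mathrm i\epsilon z_k)^{-2}$ for $\epsilon>0$. The functions $\varphi_1$ and $\varphi_\epsilon/\varphi_1$ are multipliers of $Y$, since they correspond to functions holomorphic near $\overline{\mathbb D}{}^d$. By dilation invariance, all the $\varphi_\epsilon$ have the same multiplier norm.

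Let $Y_0=\varphi_1Y$. Then $\varphi_\epsilon f\in Y_0$ for every $f\in Y$. By (2.1), functions in $Y_0$ and their derivatives are $O(\prod_k(1+|x_k|)^{-2})$ when $y$ stays in a compact subset of $(0,\infty)^d$. If $X=\mathcal H_t$ with $t\le1$, then $X\subseteq H^2(\mathbb D^d)$, and so $Y_0\subseteq H^2(\mathbb H^d)$.

### 2.3. Square functions

For a function $b$ on $\mathbb H^d$, set
$$\|b\|_*=\Big\|\Big(\int_{(0,\infty)^d}|b(\cdot+\mathrm iy)|^2\,\mathbf y^{-\alpha}\,\frac{dy}{\mathbf y}\Big)^{1/2}\Big\|_{L^p(\mathbb R^d)} .$$
Let $\mathfrak M$ be the composition of the $d$ one-variable Hardy–Littlewood maximal operators. We use two classical inequalities, valid for $1<q<\infty$.

**(FS)** For any $\sigma$-finite measure $\nu$, the operator $\mathfrak M$ is bounded on $L^q(\mathbb R^d;L^2(\nu))$ [13].

**(LP)** Let $\Phi_y(x)=\prod_{k\in A}y_k^{-1}(x_k/y_k\pm\mathrm i)^{-\sigma_k}$, with integers $\sigma_k\ge2$. Let $*$ denote convolution in the variables indexed by $A$. Then [14]
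$$\Big\|\Big(\int|\Phi_y*g|^2\prod_{k\in A}\frac{dy_k}{y_k}\Big)^{1/2}\Big\|_q\le C\|g\|_q .$$

**Lemma 2.1.** *Let $\sigma_1,\dots,\sigma_d\ge\tau+2$ be integers. Suppose that $b$ is measurable, vanishes for $y$ outside a compact set, and is $O(\prod_k(1+|x_k|)^{-2})$. Then*
$$F(z)=\int_{\mathbb H^d}b(w)\prod_k\Big(\frac{z_k-x_k}{y_k}+\mathrm i\Big)^{-\sigma_k}\frac{dx\,dy}{\mathbf y^2}$$
*satisfies $\|F\|_Y\le C\|b\|_*$, with $C$ independent of $b$.*

*Proof.* The integral converges in $Y$, and $F=\int\Phi_y*b(\cdot+\mathrm iy)\,dy/\mathbf y$ on $\mathbb R^d$. For $X=H^p$, pair $F$ with $g\in L^{p'}$ and apply the Cauchy–Schwarz inequality in $y$, Hölder's inequality in $x$, and (LP).

For $X=\mathcal H_t$, taking Fourier transforms in $x$ gives
$$\hat F(\xi)=c\int\hat b(\xi,y)\prod_k(y_k\xi_k)^{\sigma_k-1}e^{-y_k\xi_k}\,\frac{dy}{\mathbf y}.$$
Since $2\sigma_k-2+\alpha>0$, the Cauchy–Schwarz inequality yields
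$$|\hat F(\xi)|^2\prod_k\xi_k^\alpha\le C\int|\hat b(\xi,y)|^2\,\mathbf y^{-\alpha}\frac{dy}{\mathbf y}.$$
Integrate in $\xi$ and use Plancherel's theorem. ∎

## 3. Uniform division

In this section we divide by all affine images of a module at once. The bounds are uniform, and the division operator depends smoothly on the image.

Let $E$ be a Hilbert space with orthonormal basis $\varepsilon_1,\dots,\varepsilon_{\dim E}$. Give $E[u]$ the inner product for which the monomials $u^\beta\varepsilon_l$ are orthonormal. An *affine image* of a module $N\subseteq E[u]$ is a module $\{T(q\circ L):q\in N\}$, where $T\in GL(E)$ and $L$ is an invertible affine map of $\mathbb C^d$.

**Proposition 3.1.** *Given a module $N\subseteq E[u]$ and $\rho>0$, there are an integer $n$, a radius $0<\rho'<\rho$ and a $C^\infty$ map*
$$\Theta:\prod_{k=0}^n\operatorname{End}(E[u]_{\le k})\to\mathcal B\big(H^\infty(\rho\mathbb D^d)\otimes E,\ H^\infty(\rho'\mathbb D^d)\otimes E[u]_{\le n}\big)$$
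*with the following property. Let $N'$ be an affine image of $N$, and let $P=(P_k)$ be the tuple of orthogonal projections onto the spaces $N'_{\le k}$. Then, for every $f$,*
$$\Theta(P)f=\sum_ja_j\otimes g_j\qquad\text{with }g_j\in N'_{\le n}.$$
*If $f$ belongs locally to $N'$ on $\rho\mathbb D^d$, then $f=\sum_ja_jg_j$ on $\rho'\mathbb D^d$.*

*Proof.* **Step 1: a compact family.** The numbers $h(k)=\dim N'_{\le k}$ do not depend on $N'$. Consider the product over $k\ge0$ of the Grassmannians of $h(k)$-dimensional subspaces of $E[u]_{\le k}$. Let $\mathcal K$ be the closure in this product of the set of sequences $(N'_{\le k})_k$. It is compact.

Fix $J=(J_k)\in\mathcal K$. The inclusions $J_k\subseteq J_{k+1}$ and $u_iJ_k\subseteq J_{k+1}$ pass to limits. Identify $E[u]_{\le k}$ with the homogeneous part of degree $k$ of $E[u_0,u]$. Then $\bigoplus_kJ_k$ is a graded submodule of $E[u_0,u]$.

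Order the monomials $u_0^{\beta_0}u^\beta\varepsilon_l$ first by degree. Within a degree, declare a monomial larger when $(\beta_d,\dots,\beta_1,l)$ is lexicographically smaller. Let $G_1,\dots,G_q$ be a monic homogeneous Gröbner basis of $\bigoplus_k J_k$, with degrees $n_j$ and leading monomials $G_j^0$. By Macaulay's theorem [12, Chapter 15], exactly $h(K)$ monomials of degree $K$ are divisible by some $G_j^0$. Setting $u_0=1$ gives $g_j\in J_{n_j}$ and monomials $g_j^0$. Put $n=\max_j n_j$.

**Step 2: division near $J$.** Fix an integer $b>\max(n,\dim E)$ and a number $0<\theta<\min(1,\rho)$. Let $\mathcal A$ be the Banach space of power series with norm
$$\Big\|\sum c_{\beta,l}u^\beta\varepsilon_l\Big\|=\sum|c_{\beta,l}|\,\theta^{\,l+b\beta_1+\dots+b^d\beta_d}.$$
Scalar series are normed in the same way, with $l$ omitted. Among the monomials of $g_j$, the leading one has the strictly smallest exponent of $\theta$. So we may choose $\theta$ such that $\|g_j-g_j^0\|<\frac12\|g_j^0\|$ for all $j$. The same inequalities hold for $g_j'=P_{n_j}g_j$ when $P$ lies in an open neighborhood $\mathcal U_J$ of the tuple of projections onto $J_0,\dots,J_n$.

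Assign each monomial of $E[u]$ to the first $g_j^0$ that divides it, if there is one. This gives linear maps $a_j$ and $R$ on $\mathcal A$ with
$$f=\sum_ja_j(f)g_j^0+Rf,\qquad \|f\|=\sum_j\|a_j(f)\|\,\|g_j^0\|+\|Rf\| .$$
The operator $Qf=\sum_ja_j(f)(g_j^0-g_j')$ has norm at most $\frac12$. Since $(I-Q)f=\sum_ja_j(f)g_j'+Rf$, we obtain
$$f=\sum_ja_j\big((I-Q)^{-1}f\big)\,g_j'+R(I-Q)^{-1}f.\tag{3.1}$$

**Step 3: the remainder.** Suppose that $P\in\mathcal U_J$ comes from an affine image $N'$, so that $g_j'\in N'_{\le n_j}$. We claim that $R(I-Q)^{-1}$ vanishes on $N'$.

For $K\ge n$, repeat Step 2 on $E[u]_{\le K}$, now assigning each homogeneous monomial of degree $K$ to the first $G_j^0$ that divides it. The coefficient of $g_j^0$ then has degree at most $K-n_j$. We obtain operators $R_K$ and $Q_K$ on $E[u]_{\le K}$ with $\|R_K\|\le1$ and $\|Q_K\|\le\frac12$.

The range of $R_K$ has codimension $h(K)$, so the kernel of $R_K(I-Q_K)^{-1}$ has dimension $h(K)$. By the analogue of (3.1), this kernel is contained in $N'_{\le K}$. The dimensions agree, so the kernel equals $N'_{\le K}$.

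The two assignments agree on monomials of $E[u]$ of degree at most $K-n$. Hence, for a fixed polynomial $f$ and fixed $i$, we have $R_KQ_K^if=RQ^if$ for all large $K$. These terms have norm at most $2^{-i}\|f\|$. For $f\in N'$, we may therefore let $K\to\infty$ in $\sum_iR_KQ_K^if=0$. This proves the claim.

If $f$ belongs locally to $N'$ on $\rho\mathbb D^d$, then (L2) and Taylor expansion show that $f$ lies in the closure of $N'$ in $\mathcal A$. So the remainder in (3.1) vanishes for $f$ as well.

**Step 4: patching.** The inclusions $H^\infty(\rho\mathbb D^d)\otimes E\subseteq\mathcal A\subseteq H^\infty(\theta^{b^d}\mathbb D^d)\otimes E$ are bounded. Thus
$$\Theta_J(P)f=\sum_ja_j\big((I-Q)^{-1}f\big)\otimes g_j'$$
is smooth in $P\in\mathcal U_J$ and has the required properties there. Finitely many of the sets $\mathcal U_J$ cover $\mathcal K$. Take the largest of their degrees and the smallest of their radii. Combine the maps $\Theta_J$ using smooth functions supported in the $\mathcal U_J$ whose sum is $1$ on the image of $\mathcal K$. ∎

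## 4. A reproducing formula

Fix a module $M\subseteq\mathcal R^r$, now viewed on $\mathbb H^d$. For $w\in\mathbb H^d$ put
$$f_w(u)=f(w+yu),\qquad M^w=\{q_w:q\in M\}.$$
The aim of this section is Proposition 4.4. It represents each function that belongs locally to $M$ as an integral of rational functions with numerators in $M$.

### 4.1. Lifting Koszul cycles

Let $\Lambda^j$ be the $j$th exterior power on generators $e_1,\dots,e_d$. Set
$$\mathcal W^{j}=\mathbb C^r\otimes\mathbb C[u,v]\otimes\Lambda^j\quad(j\ge0),\qquad \mathcal W^{-1}=\mathbb C^r\otimes\mathbb C[u].$$
For $j\ge1$, let $\delta:\mathcal W^j\to\mathcal W^{j-1}$ be the antiderivation with $\delta e_k=u_k-v_k$. On $\mathcal W^0$, let $\delta c=c(u,u)$. These maps are $\mathbb C[u]$-linear, and they extend to functions holomorphic in $u$.

Define $H:\mathcal W^j\to\mathcal W^{j+1}$ by $(Hg)(u,v)=g(v)$ for $j=-1$, and by
$$Hc=\sum_ke_k\wedge\int_0^1(\partial_{u_k}c)(v+\theta(u-v),v)\,\theta^j\,d\theta\qquad(j\ge0).$$
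This is the usual Koszul homotopy in the variable $u-v$. We have $\delta Hg=g$ on $\mathcal W^{-1}$, and $\delta Hc=c$ when $j\ge0$ and $\delta c=0$. The map $H$ does not raise total degree. For $j\ge0$ it preserves the property of lying in a given module as a polynomial in $v$.

Let $\pi(w)$ be the substitution
$$u\mapsto w+yu,\qquad v\mapsto w+yv,\qquad e_k\mapsto y_ke_k .$$
It commutes with $\delta$.

Start with $E_{-1}=\mathbb C^r$, $Z_{-1}=M\subseteq E_{-1}[u]$, $m_{-1}=0$ and $\rho_{-1}=\frac14$. For $j=0,\dots,d$ in turn, apply Proposition 3.1 to $Z_{j-1}$ and $\rho_{j-1}$. Call the resulting degree, radius and map $n_j$, $2\rho_j$ and $\Theta_j$. Then put
$$m_j=m_{j-1}+n_j,\qquad E_j=\mathbb C^r\otimes\mathbb C[v]_{\le m_j}\otimes\Lambda^j,$$
$$Z_j=\{c\in\mathbb C[u]\otimes M_{\le m_j}\otimes\Lambda^j:\ \delta c=0\}\subseteq E_j[u].$$
In the last formula $M$ is taken in the variable $v$. The module $\pi(w)Z_j$ is an affine image of $Z_j$, and it is obtained from $M^w$ by the same rule.

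Evaluate $\Theta_j$ at the projections associated with $\pi(w)Z_{j-1}$. If it sends $c$ to $\sum_ia_i\otimes g_i$, define $\sigma_j(w)c=\sum_ia_i(u)\,Hg_i$. This gives operators
$$\sigma_j(w):H^\infty(\rho_{j-1}\mathbb D^d)\otimes E_{j-1}\to H^\infty(2\rho_j\mathbb D^d)\otimes E_j$$
with the following properties.

**(a)** For every $c$, the function $\sigma_j(w)c$ takes values in $M^w_{\le m_j}\otimes\Lambda^j$.

**(b)** If $c$ belongs locally to $M^w$, then $\delta\sigma_0(w)c=c$.

**(c)** If $j\ge1$, $c$ takes values in $M^w_{\le m_{j-1}}\otimes\Lambda^{j-1}$ and $\delta c=0$, then $\delta\sigma_j(w)c=c$.

For (c), note that $c$ belongs locally to $\pi(w)Z_{j-1}$ by (L1).

### 4.2. Tame functions

Let $L_1,\dots,L_N$ be the finitely many spaces $(Z_{j-1})_{\le k}$ with $0\le j\le d$ and $k\le n_j$, the degree being taken in $u$. They lie in a finite-dimensional $\pi$-invariant space $\mathcal W$ spanned by monomials, which we take to be orthonormal. Let $\Pi_\nu(w)$ be the orthogonal projection of $\mathcal W$ onto $\pi(w)L_\nu$, and let $\Pi=(\Pi_\nu)_\nu$.

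A Banach-space-valued function on $\mathbb H^d$ is *tame* if it is a $C^\infty$ function of $\Pi(w)$. Each $\sigma_j$ is tame. Put
$$D_k=y_k\frac{\partial}{\partial x_k},\qquad D_A=\prod_{k\in A}D_k,\qquad \eta_k(w)=\sum_\nu\|D_k\Pi_\nu(w)\| .$$

**Lemma 4.1.** *Tame functions are bounded, and products of tame operator-valued functions are tame. If $\Gamma$ is tame, then so are $D_k\Gamma$ and $y_k\partial_{y_k}\Gamma$. For nonempty $A$,*
$$\|D_A\Gamma(w)\|\le C\min_{k\in A}\eta_k(w).$$

*Proof.* The first two assertions hold because $\Pi$ takes values in a compact set. Let $T_k=\partial_{u_k}+\partial_{v_k}$, and let $B_k$ multiply each monomial by its degree in $u_k,v_k,e_k$. Then $D_k\pi=T_k\pi$ and $y_k\partial_{y_k}\pi=(B_k+\mathrm iT_k)\pi$. Consequently
$$D_k\Pi_\nu=(I-\Pi_\nu)T_k\Pi_\nu+\Pi_\nu T_k^*(I-\Pi_\nu).\tag{4.1}$$
The same formula holds for $y_k\partial_{y_k}\Pi_\nu$ with $B_k+\mathrm iT_k$ in place of $T_k$. The chain rule now shows that the derivatives are tame, and that $\|D_k\Gamma\|\le C\eta_k$. Since the $D_k$ commute, we may apply this bound to the tame function $D_{A\setminus\{k\}}\Gamma$ for any $k\in A$. ∎

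### 4.3. The formula

Introduce parameters $\zeta,z\in\mathbb C^d$ and make the identifications
$$u=\frac{\zeta-w}{y},\qquad v=\frac{z-w}{y},\qquad e_k=\frac{dw_k}{y_k},\qquad \bar e_k=\frac{d\bar w_k}{y_k}.$$
On forms of positive holomorphic degree, $\delta$ becomes contraction with $\sum_k(\zeta_k-z_k)\partial/\partial w_k$. Let $\bar\partial$ act in $w$, with $\zeta$ and $z$ held fixed. It anticommutes with this contraction. In the variables $w,u,v$ it is given by
$$\bar\partial=\sum_k\bar e_k\wedge\Big(y_k\frac{\partial}{\partial\bar w_k}-\frac{\mathrm i}2B_k\Big).\tag{4.2}$$

For holomorphic $f:\mathbb H^d\to\mathbb C^r$, define $(j,j)$-forms by
$$c^0=\sigma_0(w)f_w,\qquad c^{j+1}=\sigma_{j+1}(w)\,\bar\partial c^j\quad(0\le j<d).$$
Here we write $\bar\partial c^j=\sum_Jb_J\wedge\bar e_J$ and apply $\sigma_{j+1}(w)$ to each $b_J$. Let $\gamma^j$ be obtained from $c^j$ by setting $\zeta=w$, and let $\gamma=\sum_j\gamma^j$. For fixed $z$, let $\delta_z$ be contraction with $\sum_k(w_k-z_k)\partial/\partial w_k$, and put $\nabla=\delta_z-\bar\partial$.

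**Lemma 4.2.** *Each coefficient of $\gamma$ in the basis $e_I\wedge\bar e_J$ has the form $(\Gamma(w)f_w)(v)$. Here $\Gamma(w)$ maps $H^\infty(\frac12\mathbb D^d)\otimes\mathbb C^r$ into $M^w_{\le m_d}$, and $\Gamma$ is tame and independent of $f$. If $f$ belongs locally to $M$, then $\nabla\gamma=0$, and $\gamma^0=f(z)$ at $w=z$.*

*Proof.* We show by induction that $c^j=\Gamma_j(w)f_w$, where $\Gamma_j$ is tame and acts on $H^\infty(r_j\mathbb D^d)\otimes\mathbb C^r$ for some $r_j<\frac12$. This is clear for $j=0$. For the induction step, use (4.2), Lemma 4.1 and the identity
$$y_k\,\partial_{\bar w_k}f_w=\tfrac{\mathrm i}2\,u_k\partial_{u_k}f_w .$$
The derivative of $f_w$ is bounded after slightly increasing $r_j$. The operator $B_k$ is bounded from functions on $2\rho_j\mathbb D^d$ to functions on $\rho_j\mathbb D^d$. The assertion about the range follows from (a).

Suppose that $f$ belongs locally to $M$. By (b), $c^0=f(\zeta)$ when $z=\zeta$. Hence $\bar\partial c^0$ vanishes when $z=\zeta$, that is, $\delta\bar\partial c^0=0$. As polynomials in $z$, the coefficients of $c^j$ lie in the fixed space $M_{\le m_j}$, and so do those of $\bar\partial c^j$. Thus (c) gives $\delta c^1=\bar\partial c^0$.

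If $\delta c^j=\bar\partial c^{j-1}$, then $\delta\bar\partial c^j=-\bar\partial\delta c^j=0$, and (c) gives $\delta c^{j+1}=\bar\partial c^j$. The forms $c^j$ are holomorphic in $\zeta$, so setting $\zeta=w$ commutes with $\bar\partial$. Therefore $\delta_z\gamma^{j+1}=\bar\partial\gamma^j$ for $j<d$. Also $\bar\partial\gamma^d=0$ for reasons of degree. ∎

The next lemma is from [2]. We include its short proof.

**Lemma 4.3.** *Let $G$ be a smooth compactly supported form with $\nabla G=0$. Let $G_0$ be its part of degree zero, and let $G_{\rm top}$ be the coefficient of $\bigwedge_k(dw_k\wedge d\bar w_k)$. Then*
$$G_0(z)=(-1/\pi)^d\int G_{\rm top}\,dx\,dy .$$

*Proof.* Write $G=a+dw_d\wedge b+d\bar w_d\wedge c+dw_d\wedge d\bar w_d\wedge g$, where $a,b,c,g$ contain neither $dw_d$ nor $d\bar w_d$. Let $\nabla'$ act in $w'=(w_1,\dots,w_{d-1})$. The equation $\nabla G=0$ gives
$$\nabla'g=-\partial_{\bar w_d}b,\qquad (w_d-z_d)g=\partial_{\bar w_d}a+\nabla'c .$$
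By the first identity, $\widetilde G=-\frac1\pi\int g\,dx_d\,dy_d$ satisfies $\nabla'\widetilde G=0$. The part of degree zero of $\nabla'c$ vanishes at $w'=z'$. So the second identity and the Cauchy–Pompeiu formula give $\widetilde G_0(z')=G_0(z)$. Now use induction on $d$. ∎

**Proposition 4.4.** *Let $m=m_d+d$, and let $s\ge m+\tau+3$ be an integer. There is a tame function $\Gamma$, with $\Gamma(w)$ mapping $H^\infty(\frac12\mathbb D^d)\otimes\mathbb C^r$ into $M^w_{\le m}$, such that*
$$Sf(z)=\int_{\mathbb H^d}\frac{(\Gamma(w)f_w)(v)}{\prod_k(v_k+2\mathrm i)^s}\,\frac{dx\,dy}{\mathbf y^2},\qquad v=\frac{z-w}{y},\tag{4.3}$$
*converges absolutely for $f\in Y^r$ and $z\in\mathbb H^d$. If $f$ belongs locally to $M$, then $Sf=f$.*

*Proof.* We have $v_k+2\mathrm i=(z_k-\bar w_k)/y_k$, so $|v_k+2\mathrm i|\ge\max(1,|v_k|)$. Define
$$g_k=\frac{(2\mathrm i)^{s-1}}{(v_k+2\mathrm i)^{s-1}}+\frac{(s-1)(2\mathrm i)^{s-2}}{(v_k+2\mathrm i)^{s}}\,e_k\wedge\bar e_k .$$
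The first term equals $\big((w_k-\bar w_k)/(z_k-\bar w_k)\big)^{s-1}$. It is $1$ at $w_k=z_k$, and differentiating it shows that $\nabla g_k=0$.

Let $G=\gamma\wedge g_1\wedge\dots\wedge g_d$. By Lemma 4.2, $(-1/\pi)^dG_{\rm top}$ has the form of the integrand in (4.3), and this defines $\Gamma$. By (2.1), every coefficient of $G$ in the basis $e_I\wedge\bar e_J$ is bounded by
$$C\|f\|\,\mathbf y^{-\tau/2}\prod_k|v_k+2\mathrm i|^{m-s}.\tag{4.4}$$
This is integrable against $dx\,dy/\mathbf y^2$. Indeed, integration in $x_k$ leaves
$$y_k^{\,s-m-2-\tau/2}\,(y_k+\operatorname{Im}z_k)^{1+m-s},$$
which is integrable on $(0,\infty)$.

Suppose that $f$ belongs locally to $M$. Then $\nabla G=0$ and $G_0(z)=f(z)$. Choose smooth cutoffs $\chi_k(w_k)$ that equal $1$ within hyperbolic distance $K$ of $z_k$, vanish beyond distance $K+1$, and satisfy $|\partial_{\bar w_k}\chi_k|\le C/y_k$. The forms
$$\chi_k+\frac{\partial_{\bar w_k}\chi_k}{w_k-z_k}\,dw_k\wedge d\bar w_k$$
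are $\nabla$-closed and tend to $1$ pointwise as $K\to\infty$. For large $K$, we have $|w_k-z_k|\ge y_k/2$ on the support of $\partial_{\bar w_k}\chi_k$. So their coefficients in the basis $1,\ e_k\wedge\bar e_k$ are uniformly bounded. Multiply $G$ by these forms, apply Lemma 4.3, and use dominated convergence. ∎

## 5. A Carleson estimate

Formula (4.3) treats all $d$ scales $y_k$ independently, and its coefficients need not have finite square function. This section shows that their mixed derivatives do. We first dominate the quantities $\eta_k$ by functions on the boundary.

Let $I_w=\prod_k[x_k-y_k,x_k+y_k]\subseteq\mathbb R^d$.

**Lemma 5.1.** *There are a finite set $\mathcal Q$ of nonzero polynomials and a constant $C_0$ with the following property. Put $\mu_k=\sum_{q\in\mathcal Q}|\partial_kq/q|$. For every $w\in\mathbb H^d$, the inequalities*
$$C_0^{-1}\eta_k(w)\le y_k\,\mu_k(x')\le C_0\qquad(1\le k\le d)$$
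*hold for all $x'$ in a subset of $I_w$ of measure at least $\frac12|I_w|$.*

*Proof.* For a polynomial $q$, put $\|q\|_w=\sup\{|q(w+yu)|:\max_k|u_k|\le2\}$.

Fix $\nu$ with $L_\nu\neq0$. Let $\omega(w)$ be the exterior product of the images under $\pi(w)$ of a fixed basis of $L_\nu$. Extend $T_k$ to the exterior power of $\mathcal W$ as a derivation.

The map $\pi(w)$ is $\exp(\sum_kw_kT_k)$ followed by a dilation that is diagonal in the monomial basis. So each nonzero coordinate of $\omega(w)$ has the form $y^\beta q(w)$, with $q$ a holomorphic polynomial. Let $\mathcal Q$ consist of these polynomials, for all $\nu$.

For $a\in\mathbb C^d$, the corresponding coordinate of $\exp(\sum_ka_kT_k)\omega(w)$ is $y^\beta q(w+ya)$. It follows that
$$y^\beta\|q\|_w\le C\|\omega(w)\|,$$
and that the corresponding coordinate of $T_k\omega(w)$ is $y^\beta y_k\,\partial_kq(w)$.

Now write $\omega(w)/\|\omega(w)\|$ as the exterior product of an orthonormal basis of $\pi(w)L_\nu$. The component of $T_k\omega(w)/\|\omega(w)\|$ orthogonal to $\omega(w)$ has length equal to the Hilbert–Schmidt norm of $(I-\Pi_\nu)T_k\Pi_\nu$. With (4.1), this gives
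$$\eta_k(w)\le C\sum_{q\in\mathcal Q}\frac{y_k\|\partial_kq\|_w}{\|q\|_w}\le C'.\tag{5.1}$$
The second inequality holds because the degrees are bounded.

For polynomials $q$ of bounded degree and any $\epsilon>0$, there is $c>0$ such that
$$c\|q\|_w\le|q|\le\|q\|_w$$
on $I_w$, outside a set of measure $\epsilon|I_w|$. To see this, rescale to $w=(\mathrm i,\dots,\mathrm i)$. Then use compactness of the unit sphere in the space of polynomials, and the fact that a nonzero polynomial vanishes only on a null subset of $\mathbb R^d$.

Apply this with small $\epsilon$ to all $q\in\mathcal Q$ and all their first derivatives. On at least half of $I_w$, the function $y_k\mu_k$ is then comparable to the sum in (5.1), for every $k$. ∎

The next lemma is needed only for the spaces of Dirichlet type.

**Lemma 5.2.** *If $0<\alpha<1/d$ and $A\ne\emptyset$, then for $\phi\in L^2(\mathbb R^d)$,*
$$\int(\mathfrak M\phi)^2\prod_{k\in A}\mu_k^\alpha\,dx\le C\int|\hat\phi(\xi)|^2\prod_{k\in A}|\xi_k|^\alpha\,d\xi .$$

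*Proof.* Let $\beta=|A|\alpha<1$. For almost every choice of the other variables, $\mu_k$ is at most a sum of boundedly many functions $|x_k-c|^{-1}$ with $c$ real. The one-variable Hardy inequality [25] states that
$$\int|g|^2|x-c|^{-\beta}\,dx\le C\int|\hat g|^2|\xi|^\beta\,d\xi .$$
It therefore gives $\int|\phi|^2\mu_k^\beta\le C\int|\hat\phi|^2|\xi_k|^\beta$ for each $k\in A$.

Interpolation with change of measures [24] allows us to take geometric means of the weights on both sides. This proves the lemma with $|\phi|$ in place of $\mathfrak M\phi$. Equivalently,
$$\Big\|\prod_{k\in A}\mu_k^{\alpha/2}\,\mathcal I\psi\Big\|_2\le C\|\psi\|_2,$$
where $\mathcal I$ is the Fourier multiplier $\prod_{k\in A}|\xi_k|^{-\alpha/2}$. Since $\mathcal I$ is convolution with a positive kernel, $\mathfrak M(\mathcal I\psi)\le\mathcal I(\mathfrak M\psi)$. The boundedness of $\mathfrak M$ on $L^2$ completes the proof. ∎

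**Proposition 5.3.** *Let $\Gamma$ be a tame function with values in $\mathcal B(H^\infty(\frac12\mathbb D^d)\otimes\mathbb C^r,\mathbb C^r)$. For $f\in Y_0^r$, the function*
$$b(w)=D_1\cdots D_d\big(\Gamma(w)f_w\big)$$
*satisfies $\|b\|_*\le C\|f\|$.*

*Proof.* Let $B(w)=w+\frac12y\,\mathbb D^d$. We have $D_kf_w=y_k(\partial_kf)_w$, and the $\eta_k$ are bounded. So the Leibniz rule and Lemma 4.1 give
$$|b(w)|\le C\sum_{A}\ \prod_{k\in A}\eta_k(w)^{1/d}\ \sup_{B(w)}|y_{A'}\,\partial_{A'}f|.\tag{5.2}$$

Suppose first that $\alpha<0$, so that $X=\mathcal H_t$ with $t>1$. Then $\|f\|^2$ is a constant multiple of $\int|f|^2\mathbf y^{t-2}\,dx\,dy$. By (5.2) and the Cauchy estimates, $|b(w)|^2$ is at most a constant times the mean of $|f|^2$ over $w+\frac34y\,\mathbb D^d$. Fubini's theorem gives the result.

Now let $\alpha\ge0$, so that $f\in H^p(\mathbb H^d)^r$. Fix $A$. Let $\tilde y$ have coordinates $0$ on $A$ and $y_k/4$ for $k\in A'$. Put
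$$\phi_y(x')=y_{A'}\,\partial_{A'}f(x'+\mathrm i\tilde y),$$
$$\psi_y(x')=\prod_{k\in A}\big(y_k\mu_k(x')\big)^{1/d}\,\mathbf 1_{\{y_k\mu_k(x')\le C_0\}} .$$
Note that $\phi_y$ does not depend on the $y_k$ with $k\in A$.

On $B(w)$, the function $y_{A'}\partial_{A'}f$ is the Poisson integral of $\phi_y$ at heights comparable to $y_1,\dots,y_d$. Hence the supremum in (5.2) is at most $C\,\mathfrak M\phi_y(x')$ for every $x'\in I_w$. Average over the subset of $I_w$ given by Lemma 5.1. This shows that the term of (5.2) indexed by $A$ is at most
$$C\,\mathfrak M(\psi_y\,\mathfrak M\phi_y)(x).$$
Since $\alpha<2/d$,
$$\int\psi_y^2\prod_{k\in A}y_k^{-\alpha}\frac{dy_k}{y_k}\le C\prod_{k\in A}\mu_k^\alpha ,$$
where the product on the right is read as $1$ if $\alpha=0$. By (FS), the norm $\|\cdot\|_*$ of that term is therefore at most
$$C\,\Big\|\Big(\prod_{k\in A}\mu_k^\alpha\int(\mathfrak M\phi_y)^2\prod_{k\in A'}y_k^{-\alpha}\frac{dy_k}{y_k}\Big)^{1/2}\Big\|_p.\tag{5.3}$$

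If $\alpha=0$, apply (FS) once more. By Cauchy's formula, $\phi_y$ is a constant multiple of a convolution as in (LP), taken in the variables $A'$ with all $\sigma_k=2$. So (5.3) is at most $C\|f\|_p$.

If $\alpha>0$, then $p=2$. By Lemma 5.2, or by the boundedness of $\mathfrak M$ if $A=\emptyset$, the square of (5.3) is at most
$$C\int|\hat f(\xi)|^2\prod_{k\in A}\xi_k^\alpha\prod_{k\in A'}\Big(\int_0^\infty(y_k\xi_k)^2e^{-y_k\xi_k/2}\,y_k^{-\alpha}\frac{dy_k}{y_k}\Big)d\xi=C'\|f\|^2 .\qquad∎$$

## 6. The characterization

We first prove the half-plane form of the main theorem. It gives an explicit spanning set.

**Theorem 6.1.** *Let $M$, $m$, $s$ and $S$ be as in Proposition 4.4. Let $\mathcal M$ be the closed span in $Y^r$ of the functions*
$$q(z)\prod_k(z_k-\bar w_k)^{-s},\qquad q\in M_{\le m},\quad w\in\mathbb H^d.\tag{6.1}$$
*Then $S$ is a bounded projection of $Y^r$ onto $\mathcal M$. The space $\mathcal M$ consists exactly of the functions in $Y^r$ that belong locally to $M$.*

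*Proof.* Let $f\in Y_0^r$. Define $S_Kf$ by restricting the integral (4.3) to $y\in[1/K,K]^d$. For each $w$, the integrand is a function of the form (6.1). Its norm in $Y^r$ is $O(\prod_k(1+|x_k|)^{-2})$, with a constant depending on $f$ and $K$. So the integral converges in $Y^r$, and $S_Kf\in\mathcal M$.

Expand the numerator in (4.3) in powers of $v_k+2\mathrm i=(z_k-x_k)/y_k+\mathrm i$. The integrand becomes a finite sum
$$\sum_\sigma\Gamma_\sigma(w)f_w\ \prod_k\Big(\frac{z_k-x_k}{y_k}+\mathrm i\Big)^{-\sigma_k},\qquad s-m\le\sigma_k\le s,$$
where each $\Gamma_\sigma$ is tame. We have
$$\Big(\frac{z_k-x_k}{y_k}+\mathrm i\Big)^{-\sigma_k}=\frac1{\sigma_k-1}\,D_k\Big(\frac{z_k-x_k}{y_k}+\mathrm i\Big)^{1-\sigma_k}.$$
Integrate by parts once in each $x_k$. The restriction on the domain involves only $y$, so there are no boundary terms.

Thus $S_Kf$ is a finite linear combination of integrals as in Lemma 2.1. Their coefficients are the functions $D_1\cdots D_d(\Gamma_\sigma(w)f_w)$, restricted to $y\in[1/K,K]^d$. Lemma 2.1 and Proposition 5.3 give $\|S_Kf\|\le C\|f\|$, with $C$ independent of $K$. Since $S_Kf\to Sf$ pointwise, the convergence is weak. Hence $Sf\in\mathcal M$ and $\|Sf\|\le C\|f\|$.

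For general $f\in Y^r$, apply this to $\varphi_\epsilon f$. These functions are bounded in norm by $C\|f\|$ and tend to $f$ locally uniformly as $\epsilon\to0$. By (4.4) and dominated convergence, $S(\varphi_\epsilon f)\to Sf$ pointwise. So again $Sf\in\mathcal M$ and $\|Sf\|\le C\|f\|$.

Every element of $\mathcal M$ belongs locally to $M$, by Subsection 2.1. Conversely, if $f\in Y^r$ belongs locally to $M$, then $f=Sf\in\mathcal M$ by Proposition 4.4. ∎

*Proof of Theorem 1.1.* By Subsection 2.1, it remains to prove that (ii) implies (i) and to find the projection. Let $q_1,\dots,q_l$ generate $M$ and have degree at most $n$. Let $M'$ be the module generated by the polynomials $\prod_k(z_k+\mathrm i)^n\,q_j(\lambda(z))$. Then $f$ belongs locally to $M$ on $\mathbb D^d$ if and only if $Uf$ belongs locally to $M'$ on $\mathbb H^d$.

Let $m$ be the integer attached to $M'$ in Proposition 4.4. Since $z_k=\mathrm i(1+\lambda_k)/(1-\lambda_k)$, there is an integer $n'$ such that
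$$\tilde q(\lambda)=\prod_k(1-\lambda_k)^{n'}\,q(z(\lambda))\in M\qquad\text{for all }q\in M'_{\le m}.$$
Choose an integer $s\ge m+n'+\tau+3$. Then $U^{-1}$ sends the function (6.1) to a constant multiple of
$$\tilde q(\lambda)\prod_k\frac{(1-\lambda_k)^{s-\tau-n'}}{(1-\overline{\lambda_k(w)}\,\lambda_k)^s}.$$
The scalar factor is a product of functions of one variable with bounded derivative, so it belongs to $X$. Polynomials are dense in $X$ and are multipliers of $X$. Hence the displayed function lies in $[M]$.

Theorem 6.1, applied to $M'$, now shows that (ii) implies (i). The required projection is $U^{-1}SU$. ∎

*Proof of Corollary 1.2.* By (L1), a polynomial $q$ lies in $\mathcal O_aM$ if and only if it lies in $\mathcal R_aM$. By localization of the primary decomposition, this holds if and only if $q\in M_j$ for every $j$ with $a\in V_j$. For admissible $X$, the formula now follows from Theorem 1.1.

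For $0<p\le1$, the closure of $M$ in $(H^p)^r$ contains its closure in $(H^2)^r$ and consists of functions that belong locally to $M$. So the same formula holds.

The criterion for contracted ideals follows from irredundancy. The last assertion follows because polynomials are dense in $X$. ∎

## 7. Consequences and examples

Throughout this section $X$ is admissible, except in Example 7.4. The first corollary gives several-variable versions of familiar consequences of the Beurling–Lax theorem. The second computes the reproducing kernel of $[I]$ from the zero set of $I$. The examples illustrate item (iii) of Theorem 1.1 and the role of the hypotheses.

**Corollary 7.1.**

*(i) An $r\times l$ polynomial matrix $P$ maps $X^l$ onto a dense subspace of $X^r$ if and only if $P(a)$ has rank $r$ for every $a\in\mathbb D^d$.*

*(ii) For modules $M_1,M_2\subseteq\mathcal R^r$, we have $[M_1]\cap[M_2]=[M_1\cap M_2]$.*

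*(iii) The shift-invariant subspace generated by any family of rational functions in $X^r$ consists of the functions in $X^r$ that are locally holomorphic combinations of members of the family.*

*Proof.* For (i), the columns of $P$ generate $\mathcal O_a^r$ exactly when $P(a)$ has rank $r$.

For (ii), flatness gives $\mathcal O_aM_1\cap\mathcal O_aM_2=\mathcal O_a(M_1\cap M_2)$.

For (iii), write each generator as $q/h$, with $q\in\mathcal R^r$ and $h\in\mathcal R$ free of zeros in $\mathbb D^d$. Let $M$ be the module generated by the numerators. The subspace contains $[M]$, since $q=h\cdot(q/h)$. Each $q/h$ lies in $[M]$ by Theorem 1.1. So the subspace equals $[M]$. ∎

**Corollary 7.2.** *Let $I$ be the ideal of an algebraic set $V\subseteq\mathbb C^d$. Then $[I]$ consists of the functions in $X$ that vanish on $V\cap\mathbb D^d$. If $X=\mathcal H_t$ and the distinct points $a_1,a_2,\dots$ are dense in $V\cap\mathbb D^d$, then the reproducing kernel of $[I]$ is*
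$$\ell_t(z,w)-\lim_{n}\ \big[\ell_t(z,a_i)\big]_{i\le n}\ \big[\ell_t(a_i,a_j)\big]_{i,j\le n}^{-1}\ \big[\ell_t(a_j,w)\big]_{j\le n}.$$

*Proof.* The ideal $\mathcal O_aI$ consists of all germs that vanish on $V$ [23], so the first assertion follows from Theorem 1.1. The $n$th term of the sequence gives the kernel of the subspace of functions vanishing at $a_1,\dots,a_n$. These subspaces decrease to $[I]$. ∎

For $t\ge1$, the kernel $k(z,w)=(1-\langle z,w\rangle/d)^{-1}$ is a complete Pick factor of $\ell_t$. The representing multiplier of [8, 19] for $[I]$ is then obtained by dividing the kernel in Corollary 7.2 by $k$ and factoring the quotient. Thus it too is determined by $V\cap\mathbb D^d$.

**Example 7.3.** Identify $H^2(\mathbb D^d)^r$ with $\ell^2(\mathbb N^d;\mathbb C^r)$. The spaces $[M]^\perp$ are exactly the spaces of square-summable solutions of systems of homogeneous linear difference equations with constant coefficients on $\mathbb N^d$. Jet functionals correspond to exponentially decaying exponential polynomials.

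Item (iii) of Theorem 1.1 is therefore a spectral synthesis theorem on the orthant: every square-summable solution is a limit in $\ell^2$ of finite sums of decaying exponential-polynomial solutions. In particular, a nonzero square-summable solution exists only if there is one of the form $\beta\mapsto a^\beta c$, with $a\in\mathbb D^d$ and $0\ne c\in\mathbb C^r$. ∎

**Example 7.4.** Let $0<t<1-1/d$, and let $I$ be generated by $1-z_1\cdots z_d$, which has no zeros in $\mathbb D^d$. In $\mathcal H_t$, the squared norm of $(z_1\cdots z_d)^n$ is comparable to $(n+1)^{d(1-t)}$, and $d(1-t)>1$. Hence the sum of the Taylor coefficients of $f$ at the indices $(n,\dots,n)$ is a bounded functional of $f$. It vanishes on $I$ and equals $1$ at the constant function $1$. So Theorem 1.1 and Corollary 1.2 fail in $\mathcal H_t$. For $d=2$ this example is well known; see [4]. ∎

**Example 7.5.** Polynomial generators cannot be replaced by generators in the polydisk algebra. The function
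$$(1-z_1)\exp\Big(\frac{z_1+1}{z_1-1}\Big)$$
is continuous on $\overline{\mathbb D}{}^d$ and has no zeros in $\mathbb D^d$. It has a singular inner factor, so it generates a proper subspace of $H^2(\mathbb D^d)$. ∎

## 8. Questions and problems

Theorem 1.1 and Example 7.4 leave one value of $t$ undecided. Lemma 5.2 is where our argument uses the strict inequality $t>1-1/d$.

**Question 8.1.** For $d\ge2$, does Theorem 1.1 hold in $\mathcal H_t$ when $t=1-1/d$?

The square function estimates say nothing about bounded approximation.

**Question 8.2.** Does the weak-$*$ closure of a module $M$ in $H^\infty(\mathbb D^d)^r$ contain every bounded function that belongs locally to $M$?

Both the compactness argument of Section 3 and Lemma 5.1 use the fact that the generators are polynomials.

**Question 8.3.** Does Theorem 1.1 hold for generators that are holomorphic in a neighborhood of $\overline{\mathbb D}{}^d$?

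## References

[1] P. R. Ahern and D. N. Clark, *Invariant subspaces and analytic continuation in several variables*, J. Math. Mech. 19 (1970), 963–969.

[2] M. Andersson, *Integral representation with weights I*, Math. Ann. 326 (2003), 1–18.

[3] M. Andersson, *Integral representation with weights II, division and interpolation*, Math. Z. 254 (2006), 315–332.

[4] C. Bénéteau, G. Knese, Ł. Kosiński, C. Liaw, D. Seco and A. Sola, *Cyclic polynomials in two variables*, Trans. Amer. Math. Soc. 368 (2016), 8737–8754.

[5] A. Beurling, *On two problems concerning linear transformations in Hilbert space*, Acta Math. 81 (1949), 239–255.

[6] C. Bruce and A. Dor-On, *A proof of the Arveson–Douglas conjecture*, arXiv:2611.37464.

[7] X. Chen and K. Guo, *Analytic Hilbert Modules*, Chapman & Hall/CRC, 2003.

[8] R. Clouâtre, M. Hartz and D. Schillo, *A Beurling–Lax–Halmos theorem for spaces with a complete Nevanlinna–Pick factor*, Proc. Amer. Math. Soc. 148 (2020), 731–740.

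[9] L. Ding, X. Fang and X. Tang, *Essential normality and Schatten estimates for polynomial submodules of the Drury–Arveson shift*, arXiv:2612.05981.

[10] R. G. Douglas and V. I. Paulsen, *Hilbert Modules over Function Algebras*, Pitman Res. Notes Math. Ser. 217, Longman, 1989.

[11] R. G. Douglas, V. I. Paulsen, C.-H. Sah and K. Yan, *Algebraic reduction and rigidity for Hilbert modules*, Amer. J. Math. 117 (1995), 75–92.

[12] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[13] C. Fefferman and E. M. Stein, *Some maximal inequalities*, Amer. J. Math. 93 (1971), 107–115.

[14] R. Fefferman and E. M. Stein, *Singular integrals on product spaces*, Adv. Math. 45 (1982), 117–143.

[15] A. Galligo, *Théorème de division et stabilité en géométrie analytique locale*, Ann. Inst. Fourier 29 (1979), 107–184.

[16] R. Gelca, *Rings with topologies induced by spaces of functions*, Houston J. Math. 21 (1995), 395–405.

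[17] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[18] J.-L. Journé, *Calderón–Zygmund operators on product spaces*, Rev. Mat. Iberoamericana 1 (1985), 55–91.

[19] S. Luo, S. McCullough and G. Tsikalas, *Beurling criteria for reproducing kernels*, arXiv:2607.25088.

[20] J. H. Neuwirth, J. Ginsberg and D. J. Newman, *Approximation by $\{f(kx)\}$*, J. Funct. Anal. 5 (1970), 194–203.

[21] M. Putinar, *On dense ideals in spaces of analytic functions*, Ann. Inst. Fourier 44 (1994), 1355–1366.

[22] M. Putinar and N. Salinas, *Analytic transversality and Nullstellensatz in Bergman space*, Contemp. Math. 137 (1992), 367–381.

[23] J.-P. Serre, *Géométrie algébrique et géométrie analytique*, Ann. Inst. Fourier 6 (1956), 1–42.

[24] E. M. Stein and G. Weiss, *Interpolation of operators with change of measures*, Trans. Amer. Math. Soc. 87 (1958), 159–172.

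[25] E. M. Stein and G. Weiss, *Fractional integrals on $n$-dimensional Euclidean space*, J. Math. Mech. 7 (1958), 503–514.
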